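\documentclass[12pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}


\begin{document}

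\title[Geodesic lengths and commensurability]{Geodesic lengths and commensurability of non-arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reid asked whether hyperbolic manifolds with the same length spectrum are commensurable. In dimension $n\geq 4$, positive answers have been known only for arithmetic manifolds. We give a positive answer, in every dimension $n\geq4$, for the non-arithmetic manifolds of Agol and Belolipetsky--Thomson of large level. A closed orientable hyperbolic $n$-manifold is commensurable with such a manifold as soon as the two have the same set of geodesic lengths, or the same Laplace spectrum. It follows that for large $v$ at least $v^{av}$ commensurability classes of manifolds of volume at most $v$ are determined in this way, which is the largest possible order of growth. The proof compares the real and the $p$-adic translation lengths of elements of the fundamental group.
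\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed hyperbolic $n$-manifold and let $\cL(M)$ be the set of lengths of its closed geodesics. By the examples of Vign\'eras and Sunada, these lengths do not determine $M$, even when they are counted with multiplicity. The manifolds in those examples are always \emph{commensurable}, that is, they have a common finite cover. Reid asked whether the length spectrum always determines the commensurability class (see \cite{Reid14} and \cite[Question 1.1]{FM}). The same question for the set $\cL(M)$ is raised in \cite[Question 6.2]{LMNR}. Since the spectrum of the Laplacian determines $\cL(M)$ (\cite{DG}, \cite[\S10]{PR09}), a positive answer for $\cL(M)$ also covers isospectral manifolds.

For arithmetic manifolds the answer is positive when $n=2$ \cite{Reid92}, when $n=3$ \cite{CHLR}, and more generally when $n\not\equiv1\pmod 4$ (\cite{PR09}, \cite[Theorem 1.4]{PRsurvey}). These proofs recover a number field and an algebraic group over it from the lengths. For an arithmetic lattice this pair determines the commensurability class, but for a non-arithmetic lattice it does not. The work of Millichap and of Futer--Millichap on the non-arithmetic case points towards a negative answer. They construct incommensurable $3$-manifolds whose length spectra agree up to an arbitrarily large bound \cite{FM}. A generic hyperbolic surface is determined by its length spectrum \cite{Wolpert}, but that theorem uses deformations, which do not exist in higher dimensions. As far as we know, for $n\geq4$ the question has not been answered for a single non-arithmetic manifold $M$.

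In this paper we answer it for manifolds obtained by \emph{inbreeding}. This construction is due to Agol \cite{Agol} for $n=4$ and to Belolipetsky--Thomson \cite{BT} for all $n$ (see also \cite{BHW}). One cuts a congruence cover of an arithmetic manifold along two disjoint totally geodesic hypersurfaces and doubles the result. We show that if the level of the cover is large, then the length set of the double determines its commensurability class among all closed orientable hyperbolic $n$-manifolds. There is no restriction on $n$ modulo $4$. We also show that these manifolds fall into superexponentially many commensurability classes. We do not answer Reid's question for all non-arithmetic manifolds. In particular, we prove nothing about the hybrids of Gromov and Piatetski-Shapiro.

The idea is to use a prime $p$ at which the traces are not integral. Besides its length $\ell(\gamma)$, an element $\gamma$ has a $p$-adic length $\ell_p(\gamma)$, and for most $\gamma$ the latter is determined by the number $e^{\ell(\gamma)}$. In an inbred manifold the ratio $\ell_p/\ell$ attains its maximum on finitely many closed geodesics, and it does so with a gap. In \S\ref{sec:bounded} we show that such a gap forces every nearly extremal element to be a product of boundedly many powers of fixed elements. In \S\ref{sec:transfer} we show that the gap passes to any lattice with the same length set. Equality of lengths then becomes an exponential Diophantine equation. In \S\ref{sec:comm} we turn this equation into an identity of traces and extract a commensuration from it. The inbred manifolds are treated in \S\ref{sec:inbred}, and Appendix \ref{app} contains an irreducibility statement needed in \S\ref{sec:comm}.

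Several ingredients come from elsewhere. We use the generic elements of Prasad and Rapinchuk \cite{PR03,PR17}. Laurent's theorem was applied to products of cyclic groups of matrices in \cite{CRRZ}. The modules built in Proposition \ref{prop:structure} are a $p$-adic form of the extremal norms used for the joint spectral radius \cite{RS}. Counting manifolds by means of a free quotient goes back to \cite{BGLM} and \cite{GL}.

\section{Notation}

Throughout, $n\geq4$, and $V$ is a real vector space with a bilinear form $\ip{\,}{}$ of signature $(n,1)$. We use the hyperboloid model $\HH^n\subset V$ with a base point $o$, and we write $G$ for the group of orientation-preserving isometries. A point of $\partial\HH^n$ is identified with the null vector $\xi$ that represents it and satisfies $\ip{\xi}{o}=-1$. The action of $G$ on these normalized vectors is written $g\cdot\xi$.

Hyperbolic manifolds are closed, connected and orientable, and a \emph{lattice} is a torsion-free cocompact discrete subgroup $\Gamma\subset G$. For $\gamma\in\Gamma\setminus\{1\}$ we write $\ell(\gamma)$ for the translation length, and $\gamma^+,\gamma^-$ for the attracting and repelling fixed points. The matrix $\gamma$ is semisimple. It has simple eigenvalues $e^{\pm\ell(\gamma)}$, and its other eigenvalues have modulus $1$. If they are all equal to $1$, then $\gamma$ is a \emph{pure translation}. We put $\cL(\Gamma)=\cL(\Gamma\backslash\HH^n)=\{\ell(\gamma)\mid\gamma\neq1\}$.

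By local rigidity, the form and $\Gamma$ are defined over a number field $E\subset\R$ in a suitable basis of $V$ \cite[Chapters VI and VII]{Rag}. When two lattices are given, we conjugate them and enlarge $E$ so that one basis and one field serve for both. Fix a prime $p$ and put
\[
\|\gamma\|=\max_{\sigma,i,j}|\sigma(\gamma_{ij})|_p,\qquad
\ell_p(\gamma)=\max_{\sigma,\alpha}\log|\sigma(\alpha)|_p=\lim_{r\to\infty}\frac1r\log\|\gamma^r\|.
\]
Here $\sigma$ runs over the embeddings $\overline\Q\to\overline\Q_p$ and $\alpha$ over the eigenvalues of $\gamma$. The number $\ell_p(\gamma)$ depends only on the characteristic polynomial, and it is at most $\log\|\gamma\|$. The eigenvalues have bounded degree, so all values of $\ell_p$ lie in $\kappa\Z$ for some $\kappa>0$ depending only on $E$, $n$ and $p$.

\section{Main Results}\label{sec:main}

Let $K\neq\Q$ be a totally real field, viewed inside $\R$. Suppose that the form has a Gram matrix over $\cO_K$ which is positive definite under every other embedding of $K$. For $m\geq3$, the principal congruence subgroup $\Lambda(m)$ of $G\cap GL_{n+1}(\cO_K)$ is a lattice. Let $e_1,e_2\in\cO_K^{n+1}$ be normal vectors of hyperplanes $H_1,H_2\subset\HH^n$ at distance $\varepsilon>0$, and assume that
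\begin{equation}\label{eq:nonint}
4\cosh^2\varepsilon=\frac{4\ip{e_1}{e_2}^2}{\ip{e_1}{e_1}\ip{e_2}{e_2}}\notin\cO_K .
\end{equation}
This is automatic when $\sinh\varepsilon<2^{-[K:\Q]}$, because the other conjugates of $4\sinh^2\varepsilon$ lie in $[-4,0]$.

Let $m$ be large and let $\Lambda\subset\Lambda(m)$ be any subgroup of finite index. The images of $H_1$ and $H_2$ in $\Lambda\backslash\HH^n$ are disjoint and embedded. Cut along them, keep the component containing the common perpendicular, and double it along its boundary. We call the result an \emph{inbred manifold of level $m$}.

\begin{thm}[\S\ref{sec:gapinbred}]\label{thm:inbred}
There is $m_0$, depending on the form and on $e_1,e_2$, with the following property. Let $M$ be an inbred manifold of level $m\geq m_0$. Then $M$ is non-arithmetic, and every hyperbolic $n$-manifold $M'$ with $\cL(M')=\cL(M)$ is commensurable with $M$.
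\end{thm}

\begin{cor}
Every hyperbolic $n$-manifold with the same Laplace spectrum as such an $M$ is commensurable with $M$.
\end{cor}

\begin{example}
Take the form $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$ with $e_1=(0,1,0,\dots,0)$ and $e_2=(1,2,0,\dots,0)$. Then $4\cosh^2\varepsilon=16/(4-\sqrt2)$, which is not integral at $7$.
\end{example}

Let $c_n(v)$ be the number of commensurability classes that contain a non-arithmetic hyperbolic $n$-manifold $M$ of volume at most $v$ such that $\cL(M')=\cL(M)$ implies that $M'$ is commensurable with $M$.

\begin{thm}[\S\ref{sec:count}]\label{thm:count}
For every $n\geq4$ there are $a,b>0$ such that $v^{av}\leq c_n(v)\leq v^{bv}$ for all large $v$.
\end{thm}

The upper bound holds for the number of all hyperbolic $n$-manifolds of volume at most $v$ \cite{BGLM}, so only the lower bound is new. Both theorems rest on a criterion that makes no reference to inbreeding.

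\begin{defn}
Given $L>0$, the \emph{defect} of $\gamma$ is $D(\gamma)=L\ell(\gamma)-\ell_p(\gamma)$. A lattice $\Gamma$ has a \emph{gap} (at $p$, with slope $L$) if there is $\eta_0>0$ such that
\[
D(\gamma)\in\{0\}\cup[\eta_0,\infty)\qquad\text{for all }\gamma\in\Gamma.
\]
An element $\gamma\neq1$ is \emph{extremal} if $D(\gamma)=0$. The set of axes of extremal elements is denoted by $\cA(\Gamma)$.
\end{defn}

\begin{thm}[\S\ref{sec:comm}]\label{thm:criterion}
Let $\Gamma$ be a lattice that has a gap and contains an extremal pure translation. Then every lattice $\Gamma'$ with $\cL(\Gamma')=\cL(\Gamma)$ is commensurable with a conjugate of $\Gamma$ in $\Isom(\HH^n)$.
\end{thm}

\section{Preliminaries}

\subsection{Products of powers}\label{sec:words}

Let $\Gamma$ be a lattice. Two non-trivial elements with a common fixed point have the same axis, and they are powers of one element. No element of $\Gamma$ sends $\gamma^+$ to $\gamma^-$, since it would reverse the axis of $\gamma$ and so fix a point. As $N\to+\infty$ we have
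\begin{equation}\label{eq:proj}
\gamma^N=e^{N\ell(\gamma)}P_\gamma+O(1),\qquad\text{where}\quad P_\gamma x=\frac{\ip{x}{\gamma^-}}{\ip{\gamma^+}{\gamma^-}}\,\gamma^+ .
\end{equation}
The error term and $P_\gamma$ are bounded uniformly when the axis meets a fixed compact set. We also have $|\tr\gamma-e^{\ell(\gamma)}|\leq n$.

We will consider words
\begin{equation}\label{eq:word}
c_1^{N_1}\cdots c_m^{N_m}y,\qquad c_j\in\Gamma\setminus\{1\},\quad y\in\Gamma,
\end{equation}
up to conjugacy. Extend the indices to $\Z$ by $c_{j+m}=yc_jy^{-1}$. Then \eqref{eq:word} is conjugate to $c_2^{N_2}\cdots c_m^{N_m}c_{m+1}^{N_1}y$, so the word can be rotated. We call the tuple $(c_1,\dots,c_m,y)$ \emph{reduced} if $m\leq1$, or if $c_j$ and $c_{j+1}$ have different axes for every $j$. If it is not reduced, two neighbouring powers can be merged, which lowers $m$. A factor with a fixed exponent can be absorbed into $y$, at the cost of conjugating the later $c_j$. Distinct boundary points have non-zero inner product, so a reduced tuple with $m\geq1$ satisfies
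\begin{equation}\label{eq:nonzero}
\tr\big(P_{c_1^{\pm1}}\cdots P_{c_m^{\pm1}}\,y\big)\neq0\qquad\text{for every choice of signs.}
\end{equation}

\begin{lemma}\label{lem:additive}
If $\ell$ is additive on a semigroup $S\subset\Gamma\setminus\{1\}$, then $S$ lies in a cyclic subgroup of $\Gamma$.
\end{lemma}

\begin{proof}
Let $g,h\in S$. Every pair $(x,t)$ in the subsemigroup of $GL(V)\times\R^*$ generated by $(g,e^{\ell(g)})$ and $(h,e^{\ell(h)})$ satisfies $\det(x-t)=0$. The Zariski closure of a semigroup is a group, so this equation holds on the group generated by the two pairs. Let $u=[g,h]$. Then $e^{\ell(g)}$ is an eigenvalue of $u^Ng$ for all $N$, so $\ell(u^Ng)=\ell(g)$. If $u\neq1$, this contradicts \eqref{eq:proj} and \eqref{eq:nonzero}. Hence any two elements of $S$ commute, and they have the same axis.
\end{proof}

\subsection{Generic elements}\label{sec:generic}

We call $\gamma\in\Gamma$ \emph{generic} if $e^{\ell(\gamma)}$ has degree $2\lceil n/2\rceil$ over $E$. Its minimal polynomial then accounts for all the eigenvalues but at most one, and the determinant is $1$. Therefore any element of $G$ with entries in $E$ and with the same length as a generic $\gamma$ has the same characteristic polynomial as $\gamma$. In particular, it has the same trace and the same defect.

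The group $\Gamma$ is Zariski dense in $SO(V)$ by Borel's theorem, and $SO(V)$ is absolutely almost simple. Consider the regular semisimple $\gamma\in\Gamma$ such that the image of $\mathrm{Gal}(\overline E/E)$, acting on the characters of the maximal torus containing $\gamma$, contains the Weyl group. By \cite{PR03,PR17}, these elements form a non-empty open subset of $\Gamma$ in the profinite topology. They are generic in our sense, because the Weyl group is transitive on the non-zero weights of $V$ and $e^{\ell(\gamma)}$ is a simple eigenvalue. So there are a normal subgroup $\Delta\subset\Gamma$ of finite index and an element $\gamma_0$ such that \emph{every element of $\gamma_0\Delta$ is generic}.

\begin{lemma}\label{lem:complete}
There are a finite set $Y\subset\Gamma$ and a constant $C$ such that for every $\gamma\in\Gamma$ there is $y\in Y$ for which $\gamma y$ is generic and $\ell_p(\gamma y)\geq\log\|\gamma\|-C$. If $D\geq0$ on generic elements, then $D\geq0$ on $\Gamma$ and
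\begin{equation}\label{eq:growth}
\log\|\gamma\|\leq L\,d(o,\gamma o)+O(1)\qquad(\gamma\in\Gamma).
\end{equation}
\end{lemma}

\begin{proof}
Each coset of $\Delta$ is Zariski dense, so it contains a basis of $M_{n+1}(E)$. Let $Y$ be the union of one such basis for each coset. The entries of $\gamma$ are fixed linear combinations of the numbers $\tr(\gamma y)$ with $y\in Y\cap\gamma^{-1}\gamma_0\Delta$. Since $|\sigma\tr(\gamma y)|_p\leq e^{\ell_p(\gamma y)}$, the first assertion follows. If $D(\gamma y)\geq0$, then $\ell_p(\gamma y)\leq L\,d(o,\gamma yo)$, which gives \eqref{eq:growth}. Applying \eqref{eq:growth} to the powers of $\gamma$ gives $D(\gamma)\geq0$.
\end{proof}

\subsection{A lemma on traces}

The next lemma is the familiar description of the symmetries of matrix multiplication \cite{dG}, in the form used for matrix product states \cite{MPS}. We include the short proof.

\begin{lemma}\label{lem:three}
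For $a=1,2,3$, let $A_a$ and $B_a$ be maps from a set $I_a$ to $GL(V)$. Suppose that the image of each $A_a$ spans $\End V$ and that
\[
\tr\big(A_1(x_1)A_2(x_2)A_3(x_3)\big)=\tr\big(B_1(x_1)B_2(x_2)B_3(x_3)\big)
\]
identically. Then there is $g\in GL(V)$ with $B_1(x)B_1(x')^{-1}=gA_1(x)A_1(x')^{-1}g^{-1}$ for all $x,x'\in I_1$.
\end{lemma}

\begin{proof}
The products $A_2(x_2)A_3(x_3)$ span $\End V$. So the entries of $A_1$, as functions on $I_1$, are linear combinations of the entries of $B_1$. They are also linearly independent. Hence $B_1=\phi_1\circ A_1$ for a linear bijection $\phi_1$ of $\End V$, and in the same way $B_a=\phi_a\circ A_a$ for $a=2,3$.

Now $\tr(\phi_1(X)\phi_2(Y)\phi_3(Z))=\tr(XYZ)$, so $\phi_1(X)\phi_2(Y)=\psi(XY)$ for a linear bijection $\psi$. Taking $X=1$ or $Y=1$ shows that $\phi_1(1)$ and $\phi_2(1)$ are invertible, and then that $\phi_1(XY)=\phi_1(X)\phi_1(1)^{-1}\phi_1(Y)$. Thus $X\mapsto\phi_1(X)\phi_1(1)^{-1}$ is an algebra automorphism of $\End V$, and it is therefore inner.
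\end{proof}

\subsection{Two results on cosets}

We will use the following theorems.
\begin{itemize}
\item (Laurent \cite{Laurent}) The zero set of a finite linear combination of homomorphisms $\Z^r\to\C^*$ is a finite union of cosets of subgroups of $\Z^r$.
\item (B.\,H. Neumann \cite{Neumann}) If a group is a finite union of cosets of subgroups, then one of these subgroups has finite index.
\end{itemize}

\section{Elements of bounded defect}\label{sec:bounded}

In this section $\Gamma$ is a lattice with a gap.

\begin{prop}\label{prop:structure}
For every $B\geq0$ there is a finite list of tuples $(c_1,\dots,c_m,y)$, with all $c_j$ extremal, such that every $\gamma\in\Gamma$ with $D(\gamma)\leq B$ is conjugate to a word \eqref{eq:word} in one of these tuples. Moreover, $\cA(\Gamma)$ consists of finitely many $\Gamma$-orbits.
\end{prop}

\begin{proof}
We colour points along the axis of $\gamma$ with finitely many colours, and show that the part of $\gamma$ between two points of the same colour lies in a cyclic group that depends only on the colour. Fix $\eta>0$ with $(1+2L)\eta<\eta_0$, and a closed ball $\Omega$ about $o$ with $\Gamma\Omega=\HH^n$.

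\smallskip\noindent\emph{Step 1: boxes.} A \emph{box} is a pair $U=(U^-,U^+)$ of disjoint closed balls in $\partial\HH^n$ such that $\log|\ip{\xi}{\zeta}|$ varies by at most $\eta$ on $U^+\times U^-$. Let $S(U)$ be the set of $g\in\Gamma$ that map the complement of $U^-$ into $U^+$. This is a semigroup not containing $1$, and $g^\pm\in U^\pm$ for $g\in S(U)$.

Define the cocycle $b$ by $g\xi=e^{b(g,\xi)}\,g\cdot\xi$. From $\ip{g\xi}{g^-}=e^{\ell(g)}\ip{\xi}{g^-}$ we get
\begin{equation}\label{eq:box}
|b(g,\xi)-\ell(g)|\leq\eta\qquad(g\in S(U),\ \xi\in U^+).
\end{equation}
Evaluating the cocycle at $(gh)^+$ gives
\begin{equation}\label{eq:almostadd}
|\ell(gh)-\ell(g)-\ell(h)|\leq2\eta\qquad(g,h\in S(U)).
\end{equation}

By compactness, there are $\delta>0$ and finitely many boxes such that, for every oriented line meeting $\Omega$, one of the boxes contains the $\delta$-neighbourhoods of its two endpoints. Let $(a_t)$ be the group of pure translations along a line through $o$, with endpoints $\xi_0^\pm$. Choose $\tau>0$ such that whenever $t\geq\tau$ and $k,k'\in G$ satisfy $ko,k'o\in\Omega$, the element $ka_tk'^{-1}$ maps the complement of the $\delta$-neighbourhood of $k'\cdot\xi_0^-$ into the $\delta$-neighbourhood of $k\cdot\xi_0^+$.

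\smallskip\noindent\emph{Step 2: subdividing the axis.} Let $D(\gamma)\leq B$. Only finitely many conjugacy classes have length less than $\tau$, so assume $\ell(\gamma)\geq\tau$. Write the oriented axis of $\gamma$ as $t\mapsto ka_to$ with $k\in G$. Choose $0=t_0<\dots<t_l=\ell(\gamma)$ with steps between $\tau$ and $2\tau$. Choose $h_i\in\Gamma$ such that $k_i=h_i^{-1}ka_{t_i}$ satisfies $k_io\in\Omega$, and such that $h_l=\gamma h_0$. For $i\leq j$ put
\[
g_{ij}=h_i^{-1}h_j=k_ia_{t_j-t_i}k_j^{-1}.
\]
Then $g_{0l}$ is conjugate to $\gamma$, and the $g_{i,i+1}$ lie in a fixed finite set. Let $U_i$ be one of our boxes attached to the line with endpoints $k_i\cdot\xi_0^\pm$. If $i<j$ and $U_i=U_j$, then $g_{ij}\in S(U_i)$.

Put $s_i=-\log|\ip{h_i^{-1}\gamma^+}{o}|$. Then
\[
b(g_{ij},k_j\cdot\xi_0^+)=s_j-s_i=d(o,g_{ij}o)+O(1),\qquad s_l-s_0=\ell(\gamma).
\]

\smallskip\noindent\emph{Step 3: the $p$-adic data.} Let $F$ be a finite extension of $\Q_p$ that contains all extensions of degree at most $(n+1)[E:\Q]$, and let $\varpi$ be a uniformizer. Let $\rho$ be the direct sum of the representations of $\Gamma$ over $F$ given by the embeddings of $E$. With the maximum norm on vectors, $\rho(g)$ has norm $\|g\|$ and spectral radius $e^{\ell_p(g)}$.

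Let $v$ be an eigenvector of $\rho(\gamma)$ for an eigenvalue of largest absolute value. Choose $\beta_i\in F^*$ such that $v_i=\beta_i\rho(h_i^{-1})v$ has norm $1$, and put $r_i=\log|\beta_i|_p$. Then $r_l-r_0=\ell_p(\gamma)$. By \eqref{eq:growth} there is $C_1\geq0$, independent of $\gamma$, such that
\[
r_j-r_i\leq\log\|g_{ij}\|\leq L(s_j-s_i)+C_1\qquad(i\leq j).
\]
The numbers $\varphi_i=L(s_i-s_0)-(r_i-r_0)$ therefore satisfy $\varphi_j\geq\varphi_i-C_1$ for $i\leq j$. As $\varphi_0=0$ and $\varphi_l=D(\gamma)$, they all lie in $[-C_1,B+C_1]$.

The operators $T_{ij}=\beta_i\beta_j^{-1}\rho(g_{ij})$ satisfy $T_{ij}v_j=v_i$ and $T_{ij}T_{jj'}=T_{ij'}$, and their norms are at most $e^{B+3C_1}$. Define the $\cO_F$-modules
\[
\cM_j=\{w\mid \|T_{ij}w\|\leq1\text{ for all }i\leq j\}.
\]
Each $\cM_j$ lies between the balls of radius $e^{-B-3C_1}$ and $1$. So it belongs to a finite set that is independent of $\gamma$. Moreover $T_{ij}\cM_j\subset\cM_i$, and $v_j$ has non-zero image $\bar v_j$ in $\cM_j/\varpi\cM_j$.

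\smallskip\noindent\emph{Step 4: colours.} The \emph{colour} of the index $i$ is $(U_i,\cM_i,\bar v_i,\lfloor\varphi_i/\eta\rfloor)$. The colours lie in a finite set that is independent of $\gamma$. For a colour $(U,\cM,\bar v,*)$, let $S$ be the set of $g\in S(U)$ for which some multiple $\beta\rho(g)$, with $\beta\in F^*$, maps $\cM$ into itself and fixes $\bar v$. Such a multiple has spectral radius $1$, so $\ell_p(g)=-\log|\beta|_p$. Hence $S$ is a semigroup on which $\ell_p$ is additive.

Let $S_0$ be the set of extremal elements of $S$. For $g,h\in S_0$, \eqref{eq:almostadd} gives $D(gh)\leq2L\eta<\eta_0$, so $gh\in S_0$. Thus $S_0$ is a semigroup on which $\ell=\ell_p/L$ is additive. By Lemma \ref{lem:additive}, it is empty or it lies in a cyclic group, whose generator is then extremal.

Suppose that $i<j$ both have this colour. Then $g_{ij}\in S$ and $\ell_p(g_{ij})=r_j-r_i$. By \eqref{eq:box},
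\[
D(g_{ij})\leq\varphi_j-\varphi_i+L\eta\leq(1+L)\eta<\eta_0,
\]
so $g_{ij}\in S_0$. Now start at the index $0$, jump to the last index of the same colour, advance by one, and repeat. No colour is used twice. So $g_{0l}$ is a product of boundedly many factors, each of which lies in a fixed finite set or in one of finitely many cyclic groups with extremal generators. This proves the first assertion.

For the second, take $B=0$ and let $\gamma$ be extremal. After passing to a power, $\ell(\gamma)\geq\tau$. Let $r$ be the number of colours, and carry out the construction for $\gamma^r$ with the periodic choices $t_{i+l}=t_i+\ell(\gamma)$ and $h_{i+l}=\gamma h_i$. Two of the indices $0,l,\dots,rl$ have the same colour. So a positive power of $\gamma$ is conjugate into one of the finitely many sets $S_0$.
\end{proof}

\begin{cor}\label{cor:countable}
For every $B$, the closure $Z_B$ of $\{L\ell(\gamma)\mid D(\gamma)\leq B\}$ in $\R/\kappa\Z$ is countable.
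\end{cor}

\begin{proof}
Suppose that $D(\gamma_\nu)\leq B$ and that $L\ell(\gamma_\nu)$ converges to $x$ in $\R/\kappa\Z$. Along a subsequence, the $\gamma_\nu$ are conjugate to words \eqref{eq:word} in one tuple with extremal $c_j$. Choose the subsequence and the tuple with $m$ minimal. If $m=0$, then $x=L\ell(y)$. Otherwise the tuple is reduced and no exponent is constant on a subsequence. After inverting some $c_j$ and passing to a further subsequence, all $N_j$ tend to $+\infty$. By \eqref{eq:proj} and \eqref{eq:nonzero},
\[
\ell(\gamma_\nu)-\sum_jN_j\ell(c_j)\longrightarrow\log|\tr(P_{c_1}\cdots P_{c_m}y)|.
\]
Since $L\ell(c_j)=\ell_p(c_j)\in\kappa\Z$, the tuple determines $x$. There are only countably many tuples.
\end{proof}

\section{The length set detects the gap}\label{sec:transfer}

Non-generic elements of the same length need not have the same defect, so the following statement requires an argument.

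\begin{prop}\label{prop:transfer}
If $\Gamma$ has a gap and $\cL(\Gamma')=\cL(\Gamma)$, then $\Gamma'$ has a gap at the same prime and with the same slope.
\end{prop}

\begin{proof}
By \S\ref{sec:generic}, a generic element of $\Gamma'$ has the same length and defect as some element of $\Gamma$. So $D\geq0$ on $\Gamma'$ by Lemma \ref{lem:complete}.

Suppose that there are $g\in\Gamma'$ for which $\eta=D(g)$ is positive and arbitrarily small. We may assume that their axes meet a fixed compact set. In what follows, the implied constants do not depend on $g$ or $r$. Let $Y\subset\Gamma'$ be as in Lemma \ref{lem:complete}. For each integer $r\in[1/\eta,2/\eta]$ there is $y\in Y$ such that $h=g^ry$ is generic and
\[
\ell_p(h)\geq r\ell_p(g)-O(1)=Lr\ell(g)-O(1).
\]
We also have $\ell(h)\leq r\ell(g)+O(1)$ and $D(h)\geq0$. It follows that $\ell(h)=r\ell(g)+O(1)$, and that $D(h)\leq B$ for a constant $B$. Since $h$ is generic, $L\ell(h)$ lies in the set $Z_B$ attached to $\Gamma$.

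By \eqref{eq:proj}, $e^{\ell(h)}=e^{r\ell(g)}\tr(P_gy)+O(1)$, and $r\ell(g)\to\infty$ as $\eta\to0$. So $\tr(P_gy)$ is bounded below by a positive constant, and
\[
L\ell(h)=Lr\ell(g)+L\log\tr(P_gy)+o(1).
\]
Now $Lr\ell(g)=r\eta+r\ell_p(g)\equiv r\eta\pmod\kappa$, and the numbers $r\eta$ are $\eta$-dense in $[1,2]$. Therefore the image of $[1,2]$ in $\R/\kappa\Z$ is covered by $|Y|$ translates of the $o(1)$-neighbourhood of $Z_B$. This is impossible, because $Z_B$ is compact and has measure zero by Corollary \ref{cor:countable}.
\end{proof}

\section{From equal lengths to commensurability}\label{sec:comm}

Let $\Gamma$ and $\Gamma'$ be as in Theorem \ref{thm:criterion}. By Proposition \ref{prop:transfer}, both have a gap. Let $\gamma_0\Delta\subset\Gamma$ be the coset of \S\ref{sec:generic}. Let $c\in\Gamma$ be an extremal pure translation with axis $A$. After passing to a power we may assume that $c\in\Delta$. Put $\lambda=e^{\ell(c)}$, so that
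\[
c^N=\lambda^NP_c+(1-P_c-P_{c^{-1}})+\lambda^{-N}P_{c^{-1}}.
\]

\begin{prop}\label{prop:finite}
For every finite subset of the orbit $\Gamma A$ there is an isometry of $\HH^n$ that maps it into $\cA(\Gamma')$.
\end{prop}

\begin{proof}
Let $b_1,\dots,b_r$ be $\Gamma$-conjugates of $c$ whose axes include the given lines. The conjugates of $c$ generate a Zariski dense subgroup of $SO(V)$, so they generate the algebra $\End V$. After lengthening the list we may therefore assume that
\begin{equation}\label{eq:span}
\R[b_1]\cdots\R[b_r]\ \text{ spans }\End V.
\end{equation}

\smallskip\noindent\emph{Step 1: a family of test elements.} Put $k=15r$. We choose $\Gamma$-conjugates $c_1,\dots,c_k$ of $c$ and set $c_{i+k}=\gamma_0c_i\gamma_0^{-1}$. In the positions $5,10,\dots,k$ we place the list $b_1,\dots,b_r$ three times. We fill the other positions so that every quadruple $(c_{i-1},c_i,c_{i+1},c_{i+2})$ is \emph{admissible} in the sense of Appendix \ref{app}. To see that this is possible, note that admissibility is a non-empty Zariski open condition on the four conjugating elements (Lemma \ref{lem:open}), and that it is invariant under simultaneous conjugation. At most one member of each quadruple is prescribed, and $\Gamma$ is Zariski dense.

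The tuple $(c_1,\dots,c_k,\gamma_0)$ is reduced. For $N\in\Z^k$ the element
\[
w(N)=c_1^{N_1}\cdots c_k^{N_k}\gamma_0
\]
lies in $\gamma_0\Delta$, so it is generic. Its trace is a Laurent polynomial in the quantities $z_i=\lambda^{N_i}$, with algebraic coefficients and with exponents in $\{-1,0,1\}$. By \eqref{eq:nonzero}, the coefficients of $(z_1\cdots z_k)^{\pm1}$ are non-zero. Choose $\sigma$ with $|\sigma\lambda|_p=e^{\pm\ell_p(c)}$. Once all $N_i$ exceed some $N_0$, one of these two terms dominates the others under $\sigma$. Thus
\[
\ell_p(w(N))\geq\ell_p(c)\sum N_i-O(1),\qquad \ell(w(N))\leq\ell(c)\sum N_i+O(1).
\]
So $D(w(N))$ is bounded on the orthant $\{N_i>N_0\}$.

\smallskip\noindent\emph{Step 2: an identity of traces.} For each $N$ in this orthant, $\Gamma'$ contains an element of the same length as $w(N)$, and hence of the same trace and defect. By Proposition \ref{prop:structure} for $\Gamma'$,
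\[
\tr w(N)=\tr\big(d_1^{N'_1}\cdots d_m^{N'_m}y\big)
\]
for some $N'\in\Z^m$ and one of finitely many tuples $(d_1,\dots,d_m,y)$ in $\Gamma'$. The $d_j$ are semisimple. So by Laurent's theorem, the solutions $(N,N')\in\Z^{k+m}$ of each of these equations form a finite union of cosets.

The projections of all these cosets to $\Z^k$ cover the orthant. Choose $q\geq1$ such that each projection of finite index is a union of cosets of $q\Z^k$. The projections of infinite index cannot cover all points of $q\Z^k$ in the orthant. So some projection contains $q\Z^k$, and on $q\Z^k$ we can take $N'$ to be an affine function of $N$. After absorbing the constant terms we obtain
\begin{equation}\label{eq:identity}
\tr\big(c_1^{N_1}\cdots c_k^{N_k}\gamma_0\big)=\tr\big(d_1^{\mu_1(N)}\cdots d_m^{\mu_m(N)}y\big)\qquad\text{for all }N\in q\Z^k,
\end{equation}
with a new tuple in $\Gamma'$ and homomorphisms $\mu_j\colon q\Z^k\to\Z$. Take $m$ minimal. Then the tuple is reduced and all $\mu_j$ are non-zero. We extend the $\mu_j$ to linear forms on $\R^k$.

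\smallskip\noindent\emph{Step 3: each $\mu_j$ involves one variable.} Let $X$ be the group of characters of $q\Z^k$ generated by the $z_i$ and by the characters $N\mapsto\alpha^{\mu_j(N)}$, where $\alpha$ is an eigenvalue of $d_j$. After replacing $q$ by a multiple, $X$ is torsion-free. Distinct characters are linearly independent, so \eqref{eq:identity} is an identity in the group ring $\C[X]$.

For $\chi\in X$, extend $\log|\chi|$ to a linear form on $\R^k$, and call its value at $t\in\R^k$ the \emph{$t$-weight} of $\chi$. The \emph{initial part} of an element of $\C[X]$, or of a matrix over $\C[X]$, is the sum of its terms of largest $t$-weight. If $\mu_j(t)\neq0$, the initial part of $d_j^{\mu_j}$ is a character times $P_{d_j^{\pm1}}$, and it has weight $\ell(d_j)|\mu_j(t)|$. If $\mu_j(t)=0$, it is the whole matrix. The trace of the product of the initial parts is the initial part of the trace whenever it is non-zero.

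For $t$ outside finitely many hyperplanes, it is non-zero on both sides of \eqref{eq:identity} by \eqref{eq:nonzero}. Comparing weights gives
\[
\ell(c)\sum_i|t_i|=\sum_j\ell(d_j)|\mu_j(t)|.
\]
The two sides fail to be differentiable on the same set. So each $\mu_j$ is a multiple of a single coordinate $N_{i(j)}$, and every coordinate occurs. In particular $m\geq k$.

\smallskip\noindent\emph{Step 4: the order of the variables.} Fix $1\leq i<k$. We claim that
\[
J_i=\{j\mid i(j)\in\{i,i+1\}\}
\]
is an interval in the cyclic order on $\Z/m$. Take $t_i=t_{i+1}=0$, and let all other coordinates of $t$ be $1$. Up to a unit, the initial part of the left side of \eqref{eq:identity} is
\[
\ip{c_{i-1}^-}{c_i^{N_i}c_{i+1}^{N_{i+1}}c_{i+2}^+},
\]
which is irreducible in $\C[X]$ by Lemma \ref{lem:irred}.

On the right side, the factors with $j\notin J_i$ are replaced by operators of rank one. So the trace of the product of the initial parts is a unit times $\prod_J\Phi_J$, where $J$ runs over the maximal cyclic intervals in $J_i$ and
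\[
\Phi_J=\Big\langle\zeta,\ \prod_{j\in J}d_j^{\mu_j}\,\zeta'\Big\rangle .
\]
Here $J$ is lifted to an interval of $\Z$, and $\zeta,\zeta'$ are fixed points of the elements $d_j$ just before and just after $J$. Consecutive axes have no common endpoint. Hence, for a general $t'$, the largest $t'$-weight in $\Phi_J$ is $\sum_{j\in J}\ell(d_j)|\mu_j(t')|>0$, and the same holds for $-t'$. So $\Phi_J$ is neither zero nor a unit. By irreducibility there is only one $J$, which proves the claim.

\smallskip\noindent\emph{Step 5: the isometry.} Divide $1,\dots,k$ into three consecutive blocks of length $5r$. Accordingly write $w(N)=A_1A_2A_3$, where $A_a$ depends only on the variables of the $a$-th block and $A_3$ includes $\gamma_0$. The powers of $b_i^q$ span $\R[b_i]$. So by \eqref{eq:span}, the values of each $A_a$ on $q\Z^{5r}$ span $\End V$.

The set of $j$ for which $i(j)$ lies in a given block is the union of a chain of overlapping intervals $J_i$, so it is a cyclic interval. After a rotation, the right side of \eqref{eq:identity} is therefore $\tr(B_1B_2B_3)$ or $\tr(B_1B_3B_2)$, where $B_a\in\Gamma'$ depends only on the variables of the $a$-th block. An element of $G$ has the same trace as its inverse, so the second expression equals $\tr(B_1^{-1}B_2^{-1}B_3^{-1})$. In both cases Lemma \ref{lem:three} applies. Since $A_1$ takes the values $1$ and $b_i^q$, we obtain $g\in GL(V)$ with $gb_i^qg^{-1}\in\Gamma'$ for all $i$.

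The $b_i^q$ generate the algebra $\End V$, and they preserve both $\ip{x}{x'}$ and $\ip{gx}{gx'}$. So these two forms are proportional, and the factor is positive because of the signature. After multiplying $g$ by a scalar, we have $g\in\Isom(\HH^n)$. The element $gb_i^qg^{-1}$ has the same eigenvalues as $c^q$, so it is extremal. Thus $g$ maps the axis of each $b_i$ into $\cA(\Gamma')$.
\end{proof}

An isometry that fixes a set of boundary points spanning $V$ is the identity. Indeed, it multiplies the corresponding null vectors by positive scalars, any two of which have product $1$.

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Choose a finite set $\cA_0\subset\Gamma A$ whose endpoints span $V$, and put
\[
\cG=\{g\in\Isom(\HH^n)\mid g\cA_0\subset\cA(\Gamma')\}.
\]
By Proposition \ref{prop:structure}, the family $\cA(\Gamma')$ is locally finite. So $\cG$ is closed and discrete. It is invariant under left multiplication by the cocompact group $\Gamma'$, and is therefore a finite union of cosets $\Gamma'g_1,\dots,\Gamma'g_s$.

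Let $\gamma\in\Gamma$. Proposition \ref{prop:finite}, applied to $\cA_0\cup\gamma\cA_0$, gives an isometry $g$ such that $g$ and $g\gamma$ both lie in $\cG$. Hence $\gamma\in g_i^{-1}\Gamma'g_j$ for some $i,j$. Each non-empty set $\Gamma\cap g_i^{-1}\Gamma'g_j$ is a coset of $\Gamma\cap g_i^{-1}\Gamma'g_i$. By Neumann's theorem, one of these subgroups has finite index in $\Gamma$. It is then a lattice, so it also has finite index in $g_i^{-1}\Gamma'g_i$.
\end{proof}

\section{Inbred manifolds}\label{sec:inbred}

We return to the setting of \S\ref{sec:main} and compute norms in the basis given there. Let $r_H$ denote the reflection in a hyperplane $H$. Let $\alpha$ be the common perpendicular segment of $H_1$ and $H_2$, and let $A$ be the line containing it. Then $c=r_{H_1}r_{H_2}$ is a pure translation of length $2\varepsilon$ along $A$. Since $e^{2\varepsilon}+2+e^{-2\varepsilon}=4\cosh^2\varepsilon$, condition \eqref{eq:nonint} gives a prime $p$ with $\ell_p(c)>0$. We put
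\[
L=\ell_p(c)/2\varepsilon .
\]

\subsection{The gap}\label{sec:gapinbred}

We need a quantitative form of \cite[Lemma 3.1]{BT}.

\begin{lemma}\label{lem:far}
Given $R>0$, the following holds for all large $m$ and all $\gamma\in\Lambda(m)$.
\begin{enumerate}
\item For $i=1,2$, either $\gamma e_i=e_i$ or $d(H_i,\gamma H_i)\geq R$.
\item Either $d(H_1,\gamma H_2)=\varepsilon$ or $d(H_1,\gamma H_2)\geq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $x=\ip{e_i}{\gamma e_j}-\ip{e_i}{e_j}$ lies in $m\cO_K$. By the Cauchy--Schwarz inequality, its conjugates under the other embeddings of $K$ are bounded independently of $\gamma$ and $m$. If $x\neq0$, its norm is at least $m^{[K:\Q]}$ in absolute value. So $|x|$, and with it $d(H_i,\gamma H_j)$, is large when $m$ is large. If $x=0$ and $i\neq j$, the distance is $\varepsilon$. If $x=0$ and $i=j$, the equality case of Cauchy--Schwarz at a definite embedding gives $\gamma e_i=e_i$.
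\end{proof}

We say that the $\Lambda(m)$-translates of $H_i$ have \emph{type} $i$. The reflection in such a hyperplane has the same norm as $r_{H_i}$, because elements of $\Lambda(m)$ have norm $1$. Suppose that $H$ and $H'$ have different types and lie at distance $\varepsilon$. Then $r_Hr_{H'}$ has norm at most $\|r_{H_1}\|\,\|r_{H_2}\|$, and it satisfies the same cubic equation as $c$. So the norm of its $N$-th power is at most a constant times $e^{N\ell_p(c)}$. Thus there is $C_2$, \emph{independent of $m$}, such that an alternating product of $a+1$ reflections satisfies
\begin{equation}\label{eq:block}
\|r_Hr_{H'}r_H\cdots\|\leq C_2\,e^{L\varepsilon a}.
\end{equation}
Fix $R>10\varepsilon$ with $LR/2\geq1+\log C_2$. Let $m_0\geq3$ be such that Lemma \ref{lem:far} holds for this $R$ and all $m\geq m_0$.

Let $m\geq m_0$, and let $\Lambda\subset\Lambda(m)$ have finite index. Let $W$ be the closure of the component of $\HH^n\setminus\Lambda(H_1\cup H_2)$ that contains the interior of $\alpha$, and let $\Pi$ be its stabilizer in $\Lambda$. Let $\widehat\Gamma$ be the group generated by $\Pi$ and the reflections in the boundary hyperplanes of $W$. The $\widehat\Gamma$-translates of $W$ tile $\HH^n$, and the stabilizer of $W$ is $\Pi$. We call the boundary hyperplanes of the tiles \emph{walls}. The inbred manifold is $\Gamma\backslash\HH^n$, where $\Gamma=\widehat\Gamma\cap G$.

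\begin{prop}\label{prop:inbredgap}
The lattice $\Gamma$ has a gap with slope $L$, and $c\in\Gamma$ is extremal. The walls cut every line of $\cA(\Gamma)$ orthogonally into segments of length $\varepsilon$.
\end{prop}

\begin{proof}
Both $H_1$ and $H_2$ bound $W$, so $c\in\Gamma$, and $D(c)=0$ by the choice of $L$. Let $\gamma\in\Gamma\setminus\{1\}$. If its axis crosses no wall, then $\gamma^2$ stabilizes a tile and is conjugate into $\Lambda$. In this case $\ell_p(\gamma)=0$, and $D(\gamma)$ is at least $L$ times the systole.

Otherwise, conjugate $\gamma$ in $\widehat\Gamma$ so that its axis contains an interior point $x$ of $W$. Fold the axis into $W$ by reflections. We get a billiard path that hits boundary hyperplanes $w_j$, $j\in\Z$, with $x$ lying between $w_0$ and $w_1$. There are $s\geq1$ and $\pi\in\Pi$ such that
\[
\gamma=r_{w_1}\cdots r_{w_s}\pi,\qquad w_{j+s}=\pi w_j .
\]
Call the leg of the path from $w_j$ to $w_{j+1}$ \emph{short} if its length is less than $R/2$, and \emph{long} otherwise. By Lemma \ref{lem:far}, a short leg joins hyperplanes of different types at distance $\varepsilon$. If the legs before and after $w_j$ are both short, then $w_{j-1}$ and $w_{j+1}$ have the same type and are less than $R$ apart, so they are equal.

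Suppose that all legs are short. Then the $w_j$ alternate between $w_1$ and $w_2$, and $\gamma$ preserves the line perpendicular to both. So $\gamma$ has the same axis as $r_{w_1}r_{w_2}\in\Gamma$, and the two elements have a common power. The second has the same eigenvalues as $c$. Hence $D(\gamma)=0$, and the axis has the form stated.

Suppose that there are $t\geq1$ long legs in a period. We may take $x$ on one of them. Then $r_{w_1}\cdots r_{w_s}$ is a product of $t$ alternating blocks, which together contain $s-t$ short legs. By \eqref{eq:block},
\[
\ell_p(\gamma)\leq\log\|\gamma\|\leq L\varepsilon(s-t)+t\log C_2,
\qquad\text{while}\qquad \ell(\gamma)\geq\varepsilon(s-t)+tR/2.
\]
Therefore $D(\gamma)\geq t\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inbred}]
The eigenvalues of the elements of an arithmetic lattice are algebraic integers. Since $\ell_p(c)>0$, the lattice $\Gamma$ is not arithmetic. The rest follows from Proposition \ref{prop:inbredgap} and Theorem \ref{thm:criterion}.
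\end{proof}

\subsection{Counting commensurability classes}\label{sec:count}

The hyperplanes $\Lambda(m_0)(H_1\cup H_2)$ are pairwise disjoint and cut $\HH^n$ into convex regions. Let $\mathcal T$ be the dual tree. The group $\Lambda(m_0)$ acts on it with finite quotient, and without inversions by Lemma \ref{lem:far}(1).

\begin{lemma}\label{lem:free}
There is a multiple $m$ of $m_0$ with the following property. Let $W_0$ and $\Pi_0$ be the tile and the stabilizer attached to $\Lambda=\Lambda(m)$. Then there is a homomorphism $\psi$ from $\Lambda(m)$ to the free group $\mathbf F_2$ that is surjective on $\Pi_0$ and trivial on the stabilizer of every vertex of $\mathcal T$.
\end{lemma}

\begin{proof}
The stabilizer of a region in $\Lambda(m_0)$ acts cocompactly on it. Every boundary hyperplane $H$ of the region has infinite orbit under this stabilizer. Otherwise the region would lie within a bounded distance of $H$. But the region is a half-space or is bounded by a second hyperplane at positive distance from $H$, and in both cases it contains points arbitrarily far from $H$.

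For each of the finitely many orbits of regions, choose eight distinct vectors in the orbit of a normal vector under the stabilizer. Choose $m$ so that they remain distinct modulo $m$. By Lemma \ref{lem:far}(1), the eight hyperplanes are then inequivalent under the normal subgroup $\Lambda(m)$. So every vertex of the finite graph $\Xi=\Lambda(m)\backslash\mathcal T$ has valence at least $8$.

Delete the edges given by $H_1$ and $H_2$, and let $\Xi_0$ be the component of the vertex given by the region containing $\alpha$. All valences in $\Xi_0$ are at least $4$, so $\pi_1(\Xi_0)$ has rank at least $2$. The natural map $\Lambda(m)\to\pi_1(\Xi)$ kills the vertex stabilizers and maps $\Pi_0$ onto the free factor $\pi_1(\Xi_0)$. Compose it with a retraction onto this factor and a surjection onto $\mathbf F_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The group $\mathbf F_2$ has at least $d!$ subgroups $Q$ of index $d$. To see this, let the first generator act as a fixed $d$-cycle and the second as an arbitrary permutation, and take the stabilizer of a fixed point of the set. For each such $Q$, let $W_Q$, $\Gamma_Q$ and $M_Q$ be the tile, the lattice and the inbred manifold attached to $\psi^{-1}(Q)$. Put $\cA_Q=\cA(\Gamma_Q)$. Theorem \ref{thm:inbred} applies to $M_Q$, and $\vol M_Q\leq2d\vol(\Lambda(m)\backslash\HH^n)$. It is therefore enough to show that a commensurability class contains $M_Q$ for only $O(d)$ of these $Q$.

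\smallskip\noindent\emph{The set $\cA_Q$ determines $Q$.} We claim that for $\pi\in\Pi_0$,
\[
\pi A\in\cA_Q\iff\psi(\pi)\in Q.
\]
Note that $W_0\subset W_Q$. If $\psi(\pi)\in Q$, then $\pi$ stabilizes $W_Q$, so $\pi\in\Gamma_Q$ and $\pi A\in\cA_Q$. Conversely, let $\pi A\in\cA_Q$. The segment $\pi\alpha$ has length $\varepsilon$, and its interior lies in the interior of $W_Q$. By Proposition \ref{prop:inbredgap}, its endpoints lie on walls orthogonal to it. So $\pi H_1$ bounds $W_Q$, and since it has type $1$, it is a $\psi^{-1}(Q)$-translate of $H_1$. The stabilizer of $H_1$ lies in the kernel of $\psi$, so $\psi(\pi)\in Q$.

\smallskip\noindent\emph{A common configuration.} Let $\Pi_*\subset\Pi_0\cap\ker\psi$ be the stabilizer in $\Lambda(m)$ of the region containing $\alpha$. The endpoints of the lines in $\Pi_*A$ accumulate on all of $\partial H_1$ and $\partial H_2$, so they span $V$. Fix a finite set $\cA_0\subset\Pi_*A$ whose endpoints span $V$. It is contained in every $\cA_Q$. Put
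\[
\cG_Q=\{g\in\Isom(\HH^n)\mid g\cA_0\subset\cA_Q\}.
\]

Fix a closed segment of length $\varepsilon$ on each line of $\cA_0$. Let $\mathcal U$ be a neighbourhood of $1$ in $\Isom(\HH^n)$ whose elements move all points of these segments by less than $\varepsilon/4$, and in which only the identity preserves every line of $\cA_0$. It does not depend on $Q$.

Suppose that $g,gu\in\cG_Q$ with $u\in\mathcal U$, and let $A'\in\cA_0$. Then $guA'$ passes within $\varepsilon/4$ of the midpoint $x$ of a segment of $gA'$ between two consecutive walls. These two walls are at distance $\varepsilon/2$ from $x$, and all other walls of the same tile are at distance at least $R-\varepsilon/2$. By Proposition \ref{prop:inbredgap}, $guA'$ is also perpendicular to these two walls, so $guA'=gA'$. Hence $u=1$. Comparing Haar measures, we see that $\cG_Q$ consists of $O(\vol M_Q)=O(d)$ cosets $\Gamma_Qg$.

\smallskip\noindent\emph{Conclusion.} Suppose that $M_{Q'}$ is commensurable with $M_Q$. Then some conjugate $g\Gamma_{Q'}g^{-1}$ shares a subgroup of finite index with $\Gamma_Q$. Being extremal is preserved by conjugation and by taking powers and roots, so $g\cA_{Q'}=\cA_Q$. In particular $g\in\cG_Q$. The coset $\Gamma_Qg$ determines $\cA_{Q'}=g^{-1}\cA_Q$, and hence it determines $Q'$. So there are $O(d)$ possibilities for $Q'$.
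\end{proof}

Every lattice with a non-integral trace has a slope $L=\sup\ell_p/\ell>0$ at some prime $p$. Our argument needs this supremum to be attained with a gap, and we do not know whether that is always the case.

\begin{question}
Does the length set determine the commensurability class of every lattice with a non-integral trace?
\end{question}

\appendix
\section{An irreducible matrix coefficient}\label{app}

Let $c$ be a pure translation and $\lambda=e^{\ell(c)}$. For $h_0,\dots,h_3\in G$ put $c_i=h_ich_i^{-1}$, and in this appendix represent the fixed points by the vectors $c_i^\pm=h_ic^\pm$. With $z_i=\lambda^{N_i}$, the expression
\[
\Phi(z_1,z_2)=\ip{c_0^-}{c_1^{N_1}c_2^{N_2}c_3^+}
\]
is a Laurent polynomial with exponents in $\{-1,0,1\}$. We call $(c_0,c_1,c_2,c_3)$ \emph{admissible} if the following hold.
\begin{enumerate}
\item[(a)] For $i=0,1,2$, the elements $c_i$ and $c_{i+1}$ have no common fixed point. The Newton polygon of $\Phi$ is then the square $[-1,1]^2$.
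\item[(b)] The form of bidegree $(2,2)$ obtained by homogenizing $z_1z_2\Phi$ is irreducible over $\C$.
\item[(c)] The coefficient of $z_1$ in $\Phi$, which is a Laurent polynomial in $z_2$, has no repeated root. The same holds with $z_1$ and $z_2$ exchanged.
\end{enumerate}

\begin{lemma}\label{lem:open}
Admissibility is a non-empty Zariski open condition on $(h_0,h_1,h_2,h_3)$.
\end{lemma}

\begin{proof}
Each of the three conditions is Zariski open, so it suffices to give one example. Since $n\geq4$, the space $V$ has a subspace with quadratic form $-x_0^2+x_1^2+\dots+x_4^2$. Fix $0<a<b<1$ and consider the circles $C_1,C_2\subset\partial\HH^n$ parametrized by
\[
(1,\cos s,\sin s,0,0)\quad\text{and}\quad\big(1,\ a\cos t,\ b\sin t,\ \sqrt{1-a^2}\cos t,\ \sqrt{1-b^2}\sin t\big).
\]
The inner product of these vectors is $-1+a\cos s\cos t+b\sin s\sin t$. It is negative for real $s,t$, so the circles are disjoint.

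The group $G$ is transitive on ordered pairs of distinct boundary points. So we can take $c_0^-,c_1^+,c_1^-$ to be distinct points of $C_1$, and $c_2^+,c_2^-,c_3^+$ to be distinct points of $C_2$. Choose $c_0^+$ and $c_3^-$ off the circles. Then (a) holds. As functions of $z_1$ and $z_2$, the vectors $c_1^{-N_1}c_0^-$ and $c_2^{N_2}c_3^+$ give isomorphisms over $\R$ from $\mathbb P^1$ to the conics $C_1$ and $C_2$, and $\Phi$ is their inner product. The two quadratics in (c) are real and have no real zero, so (c) holds.

For (b), consider the complex curve $a\cos s\cos t+b\sin s\sin t=1$ in $C_1\times C_2$. The inner product is a perfect pairing between the linear spans of $C_1$ and $C_2$, so the curve contains no fibre of either projection. It is a double cover of $C_1$ with discriminant
\[
a^2\cos^2s+b^2\sin^2s-1=(b^2-a^2)\sin^2s-(1-a^2).
\]
At a zero of the discriminant we have $\sin^2s>1$, so the zeros are simple. Hence the curve is irreducible.
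\end{proof}

\begin{lemma}\label{lem:irred}
Suppose that the quadruple is admissible. Let $X$ be a finitely generated torsion-free abelian group containing $z_1,z_2$ as independent elements. Then $\Phi$ is irreducible in $\C[X]$.
\end{lemma}

\begin{proof}
The saturation of the subgroup generated by $z_1,z_2$ is a direct summand of $X$. For some $\nu\geq1$, it embeds in the free abelian group on $y_1=z_1^{1/\nu}$ and $y_2=z_2^{1/\nu}$. So it suffices to show that $\Phi(y_1^\nu,y_2^\nu)$ is irreducible in $\C[y_1^{\pm1},y_2^{\pm1}]$.

The map $(y_1,y_2)\mapsto(y_1^\nu,y_2^\nu)$ is an \'etale Galois cover of the torus. By (b), the irreducible factors of $\Phi(y_1^\nu,y_2^\nu)$ have multiplicity one, and they are permuted transitively when $y_1,y_2$ are multiplied by $\nu$-th roots of unity. So their Newton polygons are translates of one another. The sum of these polygons is a square, so each of them is a square.

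It follows that the leading coefficient of each factor with respect to $y_1$ is a non-unit of $\C[y_2^{\pm1}]$. By (c), the product of these leading coefficients has no repeated root. So different factors have coprime leading coefficients. Multiplying $y_1$ by a root of unity changes a leading coefficient only by a scalar, and therefore it fixes every factor. The same argument applies to $y_2$. By transitivity there is only one factor.
\end{proof}

\end{document}
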